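\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Weighted multiparameter estimates]{Weighted estimates for multiparameter square functions and martingale transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weighted $L^p$ inequalities in any number $d$ of parameters for dyadic martingale transforms ($1<p<\infty$) and the dyadic square function ($p>2$). The bounds are of mixed $A_p$--$A_\infty$ type and, for $d\geq2$, sharp up to a logarithm. They give the optimal weak-type $A_p$ exponents, which exceed the one-parameter exponents by exactly $\frac{d-1}{dp(p-1)}$. They also give the best strong-type exponents that are valid for all $d$ at once. The upper bounds carry over to the multiple Hilbert transform. The proof combines a Bellman function of four variables with a counting argument in the lattice of scales.
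\end{abstract}

\maketitle

\section{Introduction}

In \cite{BO}, Ba\~nuelos and Os\k ekowski showed by the Bellman function method that the square function of a continuous martingale has norm $O([w]_{A_p}^{\max\{1/2,1/(p-1)\}})$ on $L^p(w)$. This exponent is optimal, and it is the same for the dyadic square function \cite{CMP}. For martingale transforms and the Hilbert transform the optimal exponent is $\max\{1,1/(p-1)\}$; see \cite{Wit,Pe2}. The present paper deals with these questions for martingales with several time parameters.

We work on $[0,1)^d$ with Lebesgue measure and write $\E$ for the integral. For a dyadic rectangle $R=I_1\times\dots\times I_d$, let $f_R$ be the average of $f$ over $R$, and let $h_R=h_{I_1}\otimes\dots\otimes h_{I_d}$ be the $L^2$-normalized Haar function. The square function and the martingale transforms are
$$ Sf=\Big(\sum_R\langle f,h_R\rangle^2\frac{\one_R}{|R|}\Big)^{1/2},\qquad Tf=\sum_R\e_R\langle f,h_R\rangle h_R,\quad \e_R\in[-1,1].$$
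For a weight $w$ and $1<p<\infty$, put $\sigma=w^{-1/(p-1)}$ and
$$[w]_{A_p}=\sup_Rw_R\sigma_R^{p-1},\qquad [w]_{A_\infty}=\sup_Rw_R\exp\big(-(\log w)_R\big).$$
Jensen's inequality gives $[w]_{A_\infty}\leq[w]_{A_p}$ and $[\sigma]_{A_\infty}\leq[w]_{A_p}^{1/(p-1)}$. When $d=1$, the sharp bounds follow from the mixed estimates
\begin{equation}\label{onepar}
\begin{split}
\|T\|_{L^p(w)\to L^p(w)}&\leq C[w]_{A_p}^{1/p}\big([w]_{A_\infty}^{1/p'}+[\sigma]_{A_\infty}^{1/p}\big),\\
\|T\|_{L^p(w)\to L^{p,\infty}(w)}&\leq C[w]_{A_p}^{1/p}[w]_{A_\infty}^{1/p'}.
\end{split}
\end{equation}
For $p>2$ these also hold for $S$, with $1/2-1/p$ in place of $1/p'$; see \cite{HL,LL,HLi}.

For $d\geq2$ the qualitative theory goes back to R.~Fefferman and Stein \cite{FS}, and quantitative questions were studied in \cite{FP,BP}. Applying the one-parameter theorems in each variable multiplies the exponents by $d$, and we know of no better published bounds for $S$ or $T$. The usual route to sharp estimates is closed, because sparse domination by rectangular averages fails \cite{BCOR,Hu}. For the strong maximal operator there has been recent progress. Lerner \cite{Le} showed that the linear $A_2$ bound fails by a logarithmic factor. Ombrosi and Rey \cite{OR} improved the iterated exponents, for instance from $2$ to $7/4$ when $d=p=2$.

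Our main result is the $d$-parameter form of \eqref{onepar}. The sum becomes a product, and the dual weight enters the weak-type bound.

\begin{theorem}\label{mainthm}
Let $d\geq1$ and $1<p<\infty$. There is $C=C(p,d)$ such that, with $K_w=C\log^C(e[w]_{A_p})$, every martingale transform satisfies
\begin{align}
\|Tf\|_{L^p(w)}&\leq K_w\,[w]_{A_p}^{1/p}\,[w]_{A_\infty}^{1/p'}\,[\sigma]_{A_\infty}^{1/p}\,\|f\|_{L^p(w)},\label{strong}\\
\|Tf\|_{L^{p,\infty}(w)}&\leq K_w\,[w]_{A_p}^{1/p}\,[w]_{A_\infty}^{1/p'}\,[\sigma]_{A_\infty}^{(d-1)/(dp)}\,\|f\|_{L^p(w)}.\label{weak}
\end{align}
If $p>2$, the same inequalities hold for $S$, with $1/p'$ replaced by $1/2-1/p$. For $d\geq2$, none of the three exponents in any of these estimates can be decreased.
\end{theorem}

In terms of $[w]_{A_p}$ alone we obtain the following.

\begin{theorem}\label{exponents}
Let $(U,\alpha)=(T,1)$ and $1<p<\infty$, or let $(U,\alpha)=(S,1/2)$ and $2<p<\infty$. Then
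\begin{align}
\|U\|_{L^p(w)\to L^{p,\infty}(w)}&\leq K_w\,[w]_{A_p}^{\alpha+\frac{d-1}{d\,p(p-1)}},\label{weakexp}\\
\|U\|_{L^p(w)\to L^{p}(w)}&\leq K_w\,[w]_{A_p}^{\alpha+\frac{1}{p(p-1)}}.\label{strongexp}
\end{align}
The exponent in \eqref{weakexp} is optimal for every $p$ and $d$. The exponent in \eqref{strongexp} is the smallest one that is valid for all $d$.
\end{theorem}

Thus the exponents stay bounded as $d$ grows. Those in \eqref{strongexp} coincide with the exponents known for one-parameter operators with matrix weights \cite{CIM,Is}. For a fixed $d$, the theorem places the optimal strong-type exponent in an interval of length $1/(dp(p-1))$. We do not determine it exactly, and we do not optimize the power of the logarithm.

There is also an analytic application. Let $H_i$ be the Hilbert transform in the $i$-th variable of $\R^d$, and define the characteristics of a weight on $\R^d$ using all rectangles with sides parallel to the axes.

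\begin{theorem}\label{hilbert}
For $1<p<\infty$, the inequalities \eqref{strong}--\eqref{strongexp}, with $\alpha=1$, hold for $H_1H_2\cdots H_d$. If $d\geq2$, no exponent in \eqref{strong} can be decreased for this operator.
\end{theorem}

The proof has two main parts. In Section \ref{bellman} a Bellman function yields an inequality which moves martingale differences from one function onto another. In Section \ref{maximal} we estimate the maximal functions that this inequality produces; the exponent $(d-1)/d$ arises there as a bound for the size of an antichain. Section \ref{interpolation} combines the two. Section \ref{sharpness} contains the examples, and the last section treats the Hilbert transform.

\section{A Bellman function inequality}\label{bellman}

\subsection{On the method of proof}
In one parameter, one stops a martingale when the weight leaves a given range of values. We replace stopping by a smooth cutoff in the density of a set $E$. The cost of the cutoff is measured by the increments of this density. After taking running maxima, the cost in one direction is monotone in all the others, and so the directions can be treated one at a time. Iterating a weighted square function inequality with a slightly perturbed weight is in the spirit of Wilson \cite{Wil}. What makes $p\neq2$ accessible is an additional martingale factor, denoted below by $Y$.

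We need some notation. The letters $c,C$ denote positive constants that depend only on $p$, $d$ and an exponent $q$ chosen later. They may change from line to line. In Sections \ref{bellman}--\ref{interpolation} all functions are real and constant on dyadic cubes of side $2^{-N}$, all sets are unions of such cubes, and no estimate depends on $N$.

Indices $n\in\{0,\dots,N\}^d$ are ordered coordinatewise, and $n\vee k$ is the coordinatewise maximum, or \emph{join}. Let $R_n(x)$ be the dyadic rectangle with sides $2^{-n_i}$ containing $x$, and put $F_n=F_{R_n}$. For $n_i<N$, let $\Delta_iF_n$ be half the difference of the averages of $F$ over the two halves of $R_n$ in direction $i$, so that $F_{n+e_i}=F_n\pm\Delta_iF_n$. Put $\Delta_iF_n=0$ if $n_i=N$. For fixed $n_i$, this is a martingale in the other indices. We may therefore form $\Delta_D=\prod_{i\in D}\Delta_i$ for $D\subset[d]=\{1,\dots,d\}$. Note that
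$$|\Delta_DF_n|\leq|F|_n,\qquad \langle F,h_{R_n}\rangle^2=|R_n|(\Delta_{[d]}F_n)^2.$$

Let $MF=\sup_n|F|_n$. Doob's inequality in each variable gives $\|MF\|_r\leq(r')^d\|F\|_r$. In particular $|\{M\one_E\geq1/4\}|\leq C|E|$. Applying this to level sets, we get
\begin{equation}\label{taub}
\E\Phi\leq C\,\E\Phi\one_E
\end{equation}
whenever $\Phi=\sup c_R\one_R$, where $c_R\geq0$ and the supremum runs over rectangles with $|R\cap E|\geq|R|/2$.

Given a set $E$, write $v=\one_E$ and define
$$\beta^i_n=\max\{(\Delta_iv_k)^2:\ k\leq n,\ k_i=n_i\}\ \ \text{if }n_i<N,\qquad \beta^i_n=1\ \ \text{if }n_i=N.$$
The function $\beta^i_n$ is constant on each $R_n$ and nondecreasing in $n_j$ for $j\neq i$. Put $\beta_n^D=\prod_{i\in D}\beta_n^i$ and $\beta_n=\beta_n^{[d]}$.

\begin{lemma}\label{marks}
For $\Lambda\geq2$ and $\Phi\geq0$ we have
$$\E\Big[\Phi\sum_n\beta_n\Big]\leq C\Lambda^C\,\E\Phi+e^{-\Lambda}|E|\,\|\Phi\|_\infty.$$
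\end{lemma}

\begin{proof}
Let $\Gamma_i=\sum_{n_i}\sup(\Delta_iv_n)^2$, with the supremum over the remaining indices. Then $\sum_n\beta_n\leq\prod_i(1+\Gamma_i)=:1+\Gamma$.

The maximal operator $M_j$ in one variable satisfies the Fefferman--Stein inequality $\E(M_jf)^2g\leq4\E f^2M_jg$. By duality,
$$\Big\|\sum_k(M_jf_k)^2\Big\|_r\leq4r\Big\|\sum_kf_k^2\Big\|_r,\qquad r\geq1.$$
Use this in each variable $j\neq i$, and then Burkholder's square function inequality in the variable $i$. This gives $\|\Gamma_i\|_r\leq Cr^C|E|^{1/r}$. By H\"older's inequality, $\|\Gamma\|_r\leq\lambda|E|^{1/r}$ with $\lambda=Cr^C$.

Now $\Gamma\leq e\lambda+(e\lambda)^{1-r}\Gamma^r$, and the last term has integral at most $\lambda e^{1-r}|E|$. Take $r$ to be a large multiple of $\Lambda$.
\end{proof}

\subsection{A special function}
Let $0<\e\leq1/2$, and let $\chi:\R\to[0,1]$ be smooth with $|\chi'|,|\chi''|\leq C$. For $x,y,v\in\R$ and $t>0$, define
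$$B(x,y,t,v)=x^2y^2t^{\e-1}\chi(v)^2.$$

\begin{lemma}\label{convex}
Let $P=(x,y,t,v)$ and $\dot P=(\dot x,\dot y,\dot t,\dot v)$, where $|\dot t|<t$. Then
\begin{multline*}
\tfrac12\big(B(P+\dot P)+B(P-\dot P)\big)-B(P)\\
\geq t^{\e-1}\Big[c\e\,\chi(v)^2y^2\dot x^2-\frac C\e\one_{\{\chi(v)>0\}}(\dot y^2+y^2\dot v^2)(x^2+\dot x^2)\Big].
\end{multline*}
\end{lemma}

\begin{proof}
The claim is clear if $\chi(v)=0$. Otherwise write $B=G^2b$, where $b=x^2t^{\e-1}$ and $G=y\chi(v)$. Subscripts $\pm$ will denote values at $P\pm\dot P$. Put $z=x\dot t/t$ and $J=t^{\e-1}(\dot x^2+z^2)$.

The derivative $L$ of $b$ in the direction $\dot P$ satisfies $|L|\leq3\sqrt{bJ}$. The second derivative is
$$t^{\e-1}\big[2(\dot x-(1-\e)z)^2+\e(1-\e)z^2\big]\geq c\e J.$$
Thus $b$ is convex. Moreover, $J$ changes by at most a constant factor along $P+s\dot P$, $|s|\leq1/2$. Taylor's formula gives $b_\pm\geq b\pm L+c\e J$.

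Let $\zeta=(\dot y^2+y^2\dot v^2)^{1/2}$. Then $|G_\pm-G|\leq C\zeta$ and $|G|\,|G_++G_--2G|\leq C\zeta^2$. Hence
$$\tfrac12(G_+^2+G_-^2)\geq G^2-C\zeta^2,\qquad |G_+^2-G_-^2|\leq C\zeta(|G|+\zeta).$$
It follows that
\begin{align*}
\tfrac12(G_+^2b_++G_-^2b_-)&\geq(G^2-C\zeta^2)(b+c\e J)-C\zeta(|G|+\zeta)\sqrt{bJ}\\
&\geq G^2b+\tfrac12c\e\,G^2J-C\e^{-1}\zeta^2(b+J).
\end{align*}
Finally, $b+J\leq2t^{\e-1}(x^2+\dot x^2)$.
\end{proof}

\begin{proposition}\label{transfer}
Let $\Lambda\geq2$, and let $\tau>0$ satisfy $|\log\tau_n|\leq\Lambda$ whenever $v_n\geq1/4$. Let $a\in\{1/4,1/2\}$ and $D\subset[d]$. Then for all $F$ and $Y$,
\begin{multline}\label{transferin}
\E\sum_n\one_{\{v_n\geq a+1/4\}}\,\beta_n^{[d]\setminus D}\,\frac{Y_n^2\,(\Delta_DF_n)^2}{\tau_n}\\
\leq C\Lambda^{2d}\sum_{D'\subset D}\E\sum_n\one_{\{v_n\geq a\}}\,\beta_n^{[d]\setminus D'}\,\frac{(\Delta_{D'}Y_n)^2\,(|F|_n)^2}{\tau_n}.
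\end{multline}
\end{proposition}

\begin{proof}
Take $\e=1/\Lambda$. By the assumption on $\tau$, we may replace $\tau_n^{-1}$ by $\tau_n^{\e-1}$ on both sides.

Fix $i$ and all indices other than $n_i$. Let $x_n$ and $y_n$ be mixed differences of $F$ and $Y$ in directions other than $i$; they are martingales in $n_i$. Let $\theta_n$ be a product of some of the $\beta_n^j$ with $j\neq i$. Choose $\chi$ equal to $0$ below $a'$ and to $1$ above $a'+1/(4d)$.

Apply Lemma \ref{convex} to $P_n=(x_n,y_n,\tau_n,v_n)$ and $\dot P=\Delta_iP_n$, multiply by $\theta_n$, and integrate. Since $B\geq0$ and $\theta_{n+e_i}\geq\theta_n$, the left side is at most $\E\theta_{n+e_i}B(P_{n+e_i})-\E\theta_nB(P_n)$. Summing over $n_i<N$, we obtain
\begin{multline*}
\E\sum_{n_i}\one_{\{v_n\geq a'+1/(4d)\}}\,\theta_n\,y_n^2(\Delta_ix_n)^2\tau_n^{\e-1}\\
\leq\frac C{\e^2}\,\E\sum_{n_i\leq N}\one_{\{v_n\geq a'\}}\,\theta_n\big[(\Delta_iy_n)^2+\beta_n^iy_n^2\big]\big[x_n^2+(\Delta_ix_n)^2\big]\tau_n^{\e-1}.
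\end{multline*}
The term $n_i=N$ accounts for the terminal value of $B$.

Apply this inequality successively for each $i\in D$. Every term produced by one step has the form required by the next. At the end, bound the mixed differences of $F$ by $|F|_n$.
\end{proof}

If $Y=1$, only $D'=\emptyset$ contributes. Lemma \ref{marks} then gives, under the same assumption on $\tau$,
\begin{equation}\label{energy}
\E\sum_n\one_{\{v_n\geq1/2\}}\,\beta_n^{[d]\setminus D}\frac{(\Delta_DF_n)^2}{\tau_n}\leq C\Lambda^C\big(\E\Phi+e^{-\Lambda}|E|\,\|\Phi\|_\infty\big),
\end{equation}
where $\Phi=\sup_n\one_{\{v_n\geq1/4\}}(|F|_n)^2/\tau_n$.

\section{A maximal estimate}\label{maximal}

Let $Q\geq e$ and $\ell=\log Q$. We write $X\lessapprox Y$ for $X\leq C\ell^CY$. In this section $\omega$ is a weight with $[\omega]_{A_r}\leq Q^C$, where $r=\max\{p,p',d+1\}$. Fix $1<q\leq2$. For a set $A$ and a family $\cR$ of rectangles, put
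$$\mathcal M_\omega(A,\cR)=\E\sup_{R\in\cR}\omega_R\Big(\frac{\omega(A\cap R)}{\omega(R)}\Big)^q\one_R.$$

\begin{proposition}\label{embedding}
For all $A$ and $\cR$ we have
\begin{equation}\label{total}
\mathcal M_\omega(A,\cR)\lessapprox[\omega]_{A_\infty}\,\omega(A).
\end{equation}
If the numbers $\log\omega_R$, $R\in\cR$, lie in an interval of length $C\ell$, then
\begin{equation}\label{level}
\mathcal M_\omega(A,\cR)\lessapprox[\omega]_{A_\infty}^{1-1/d}\,\omega(A).
\end{equation}
\end{proposition}

This passes from a condition on single rectangles to an estimate for arbitrary sets. For Carleson embeddings with product weights, such a passage is the subject of \cite{PP}. There is no product structure here, and we rely instead on the following lemma. Its proof uses compressions, a standard tool of extremal combinatorics. The hyperbolic region that appears in it is also the source of the logarithm in \cite{Le}.

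\begin{lemma}\label{lattice}
Let $\cL\subset\Z^d$ be finite and closed under joins. Suppose that $\#\{b'\in\cL:b'\geq b\}\leq W$ for every $b\in\cL$. Then $\#\cL\leq W(1+\log W)^d$, and every antichain in $\cL$ has at most $d\,W^{1-1/d}(1+\log W)^d$ elements.
\end{lemma}

\begin{proof}
Fix $i$. For $b\in\cL$, let $r(b)$ be the number of points of $\cL$ on the ray $\{b+se_i:s\geq0\}$. Let $C_ib$ be obtained from $b$ by replacing $b_i$ with $-r(b)$. The map $C_i$ is injective and has three further properties.

First, $C_ib\leq C_ib'$ implies $b\leq b'$. Otherwise $b_i'<b_i$. Joining $b'$ with the points on the ray from $b$ then shows that $r(b')\geq r(b)+1$, a contradiction.

Second, $C_i\cL$ is closed under joins. Indeed, if $b_i\geq b_i'$, the same operation gives $r(b\vee b')\geq r(b)\geq\min\{r(b),r(b')\}$.

Third, call a set $j$-compressed if each of its nonempty sections in direction $j$ has the form $\{-k,\dots,-1\}$. Then $C_i\cL$ is $i$-compressed. If $\cL$ is $j$-compressed, then so is $C_i\cL$, because the size of a section of $\cL$ in direction $i$ is a nondecreasing function of $b_j\leq-1$.

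After applying $C_1,\dots,C_d$, we get a set which contains, together with a point $-(a_1,\dots,a_d)$, all larger points with negative coordinates. By the first property, $a_1\cdots a_d\leq W$. This gives the bound for $\#\cL$.

The first property also shows that antichains are mapped to antichains. Split an antichain according to which $a_i$ is largest. Deleting that coordinate is injective, and the product of the remaining coordinates is at most $W^{1-1/d}$.
\end{proof}

We also need some standard facts. Put $u=\log\omega$ and $[\omega]=[\omega]_{A_\infty}\leq Q^C$. Jensen's inequality gives
\begin{equation}\label{bmo}
e^{u_R}\leq\omega_R\leq[\omega]e^{u_R},\qquad (|u-u_R|)_R\leq2\log(1+[\omega])\leq C\ell.
\end{equation}
Thus $|\Delta_iu_n|\leq C\ell$, and $|u-u_R|\leq C\ell$ on all but any prescribed fraction of $R$.

Let $M_R$ be the maximal operator over subrectangles of $R$. Since $e^{u_P}\leq((\omega^{1/2})_P)^2$, the $L^2$ bound for $M$ yields
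\begin{equation}\label{fw}
\E\sup_{P\subset R}e^{u_P}\one_P\leq4^d\omega(R),\qquad \E M_R\omega\leq4^d[\omega]\,\omega(R).
\end{equation}
By Buckley's theorem \cite{Bu} in each variable, $M$ has norm at most $Q^C$ on $L^r(\omega)$ and on $L^{r'}(\omega^{1-r'})$. In particular,
\begin{equation}\label{halo}
\omega(\{M\one_Z\geq1/2\})\leq Q^C\omega(Z).
\end{equation}

A family $\cS$ is \emph{sparse} if its members $R$ contain pairwise disjoint subsets of measure at least $|R|/2$. Put $\Theta=\sum_{R\in\cS}\one_R$ and $\Omega=\bigcup\cS$. Then $\E\Theta g\leq2\E\one_\Omega Mg$. Duality and Chebyshev's inequality give
\begin{equation}\label{overlap}
|\{\Theta>2e\lambda^d\}|\leq e^{-\lambda}|\Omega|\quad(\lambda\geq2),\qquad \E\Theta^r\omega\leq Q^C\omega(\Omega).
\end{equation}

\begin{proof}[Proof of Proposition \ref{embedding}]
Let $K$ be the least constant such that $\mathcal M_\omega(A,\cR)\leq K\omega(A)$ for all $A$ and $\cR$. Then $1\leq K<\infty$.

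Fix $A$ and put $\mu=\omega\one_A$. Let $\delta\leq1$ be a power of $2$, and let $\cR_\delta$ consist of those $R\in\cR$ with $\delta\leq\mu(R)/\omega(R)<2\delta$. Put
$$\Lambda=C_1\log(Q/\delta),\qquad W=K^{1/q}([\omega]/\delta)^{1/q'},$$
where $C_1$ is a large constant. The exponents in the factors $Q^C$ below do not depend on $C_1$.

As in C\'ordoba and R.~Fefferman \cite{CF}, go through $\cR_\delta$ in order of decreasing $\mu_R$, and keep a rectangle if at most half of it is covered by those already kept. This produces a sparse family $\cS$ with
$$\mathcal M_\omega(A,\cR_\delta)\leq C\delta^{q-1}\sum_{R\in\cS}\mu(R)=C\delta^{q-1}\E\Theta\mu.$$
We shall prove that
\begin{equation}\label{goal}
\E\Theta\mu\leq\Lambda^CW\omega(A),
\end{equation}
and that $W$ can be replaced by $W^{1-1/d}$ under the hypothesis of \eqref{level}. Since $q-1>1/q'$, summing \eqref{goal} over $\delta$ gives $K\lessapprox K^{1/q}[\omega]^{1/q'}$, which is \eqref{total}. The improved bound then gives \eqref{level}.

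Put $\Sigma=\sum_{R\in\cS}\omega(R)$. Call a set $Z$ \emph{negligible} if $\omega(Z)\leq Q^Ce^{-\Lambda}\Sigma$. For large $C_1$, \eqref{overlap} and the Cauchy--Schwarz inequality show that such a set satisfies
\begin{equation}\label{negl}
\E\Theta\mu\one_Z\leq\delta\Sigma/4\leq\tfrac14\E\Theta\mu.
\end{equation}

\smallskip
\emph{Step 1. The martingale $u_n$ at a typical point.} Let $\cS(x)=\{n:R_n(x)\in\cS\}$. For $n\in\cS(x)$ put $n^0=n$. Obtain $n^i$ from $n^{i-1}$ by increasing the $i$-th coordinate until $u_{n^i}\geq u_{n^{i-1}}+10\Lambda$ for the first time. If this never happens, increase it to $N$. Let $D(n)$ be the set of directions in which it does happen, and let $\pi(n)=n^d$. Then $u_{\pi(n)}\leq u_n+11d\Lambda$.

Write $k[i,j]$ for the index $k$ with its $i$-th coordinate changed to $j$. We claim that, outside a negligible set, $\Theta\leq e^\Lambda$ and the following hold.
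\begin{itemize}
\item[(i)] If $n\in\cS(x)$ and $n\leq k\leq k'$, then $u_{k'}\geq u_k-2\Lambda$.
\item[(ii)] If $n\in\cS(x)$, $i\in D(n)$ and $k\geq\pi(n)$, then $u_{k[i,\pi(n)_i]}\geq u_{k[i,n_i]}+8\Lambda$.
\item[(iii)] For every $k$, at most $\Lambda^C$ indices $n\in\cS(x)$ satisfy $n\leq k$ and $u_n\geq u_k-C_2\Lambda$, where $C_2=11d+3$.
\end{itemize}
The bound on $\Theta$ follows from Markov's inequality. For each of (i)--(iii), we find a negligible set that fills half of some rectangle around every point of failure. Then \eqref{halo} applies.

For (i), fix $R=R_n\in\cS$ and let $Z=R\cap\{\sup_{k\geq n}u_k\geq u+\Lambda\}$. By \eqref{fw}, $\omega(Z)\leq Ce^{-\Lambda}\omega(R)$. If $u_{k'}<u_k-2\Lambda$, then half of $R_{k'}$ lies in $Z$, by \eqref{bmo}. Take the union over $R$.

For (ii), fix $R=R_n$ and $i$. The possible rectangles $P=R_{n^{i-1}}$ partition $R$. Write $P=I\times J$, where $I$ is the $i$-th side. Let $I'\times J$ be the disjoint rectangles at which the rise by $10\Lambda$ first occurs. By \eqref{bmo},
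$$\sum|I'|\leq[\omega]e^{-10\Lambda}|I|.$$
For $x'\in J$, let $u_I(x')$ denote the average of $u(\cdot,x')$ over $I$. Let $Z$ be the union of the sets $I'\times\{x'\in J:u_{I'}(x')-u_I(x')\leq9\Lambda\}$. Using \eqref{bmo} on one-dimensional slices, we get
$$\omega(Z)\leq[\omega]\sum|I'|\int_Je^{u_I(x')+9\Lambda}\,dx'\leq[\omega]^2e^{-\Lambda}\omega(P).$$
If (ii) fails, then $u_{I'}-u_I$ has average less than $8\Lambda$ on some rectangle $J'\subset J$ with $x\in I'\times J'$. Its mean oscillation on $J'$ is at most $C\ell$, so half of $I'\times J'$ lies in $Z$. Take the union over $P$, $i$ and $R$.

For (iii), let $Z$ be the set of points $z$ that belong to more than $\Lambda^C$ rectangles $R\in\cS$ with $u_R\geq u(z)-(C_2+1)\Lambda$. Split $Z$ according to the integer part $m$ of $u$, and apply \eqref{overlap} to the corresponding subfamilies with $\lambda=(C_2+2)\Lambda$. This gives
$$\omega(Z)\leq\sum_{m\in\Z}e^{m+1-(C_2+2)\Lambda}\sum_{R\in\cS:\ u_R\geq m-(C_2+1)\Lambda}|R|\leq Ce^{-\Lambda}\Sigma.$$
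If (iii) fails at $k$, then half of $R_k$ lies in $Z$. The claim is proved.

\smallskip
\emph{Step 2. Corners.} A \emph{corner} at $x$ is a join of indices $\pi(n)$ with $n\in\cS(x)$. Whether $s$ is a corner depends only on $R_s(x)$. There are at most $\Theta(x)^d$ corners at $x$.

For $R\in\cS$ and $m\in\Z$, let $E_{R,m}=R\cap\{|u-m|\leq C\ell\}$. Here $C$ is so large that this set fills three quarters of every $R_s\subset R$ with $|u_s-m|\leq1$. Let $v^{R,m}$ and $\beta^{R,m}$ be associated with $E_{R,m}$ as in Section \ref{bellman}. By \eqref{bmo}, $v_k^{R,m}\geq1/2$ implies $|u_k-m|\leq C\ell$. Define
$$\gamma^R_k=\one_{\{R_k\subset R\}}\sum_m\one_{\{v_k^{R,m}\geq1/2\}}\beta_k^{R,m},\qquad V_R=\sum_k\gamma_k^R.$$
We claim that the following holds outside a further negligible set.
\begin{itemize}
\item[(iv)] If $s$ is a corner and $R_s\subset R\in\cS$, then
$$\sum_{k\geq s:\ u_k\leq u_s+\Lambda}\gamma_k^R\geq\Lambda^{-C}.$$
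\end{itemize}

Fix $R_s$ and $R$. Let $m$ be the integer part of $u_s$, and drop the superscripts $R,m$. Put $\eta=1/(32d\Lambda)$, and let $\xi_1,\dots,\xi_d$ be independent and uniform on $(0,\eta)$.

Starting at $s$, move in directions $1,\dots,d$ in turn. In direction $i$, stop as soon as the sum of $(\Delta_iv_k)^2$ along this leg, including the current index, exceeds $\xi_i$, or when $k_i=N$. For fixed $x$, the probability of ending at $k$ is at most $\eta^{-d}\beta_k$.

For fixed $\xi$, the process $v$ along this path is a one-parameter dyadic martingale. It starts at a value of at least $3/4$, and its quadratic variation is at most $d\eta$. By the inequality of Chang, Wilson and Wolff \cite{CWW}, it falls below $1/2$ on a subset of $R_s$ of relative measure at most $\exp(-(1/4)^2/(2d\eta))=e^{-\Lambda}$. At the first time it does so, $\omega_k\leq Q^C\omega_s$. Hence this subset has $\omega$-measure at most $Q^Ce^{-\Lambda}\omega(R_s)$.

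By Fubini's theorem, outside a set of twice this $\omega$-measure, the path ends in $\{k:v_k\geq1/2\}$ with probability at least $1/2$. The sum in (iv) is then at least $\eta^d/2$. Finally, the sum of $\omega(R_s)$ over all pairs $(R,R_s)$ is at most $\E\Theta^{d+1}\omega\leq Q^C\Sigma$. This proves (iv).

We next bound $V_R$ from above. Let $\Phi_m$ be the supremum of $\mu_k$ over those $k$ with $R_k\subset R$ and $v_k^{R,m}\geq1/2$. Then $\Phi_m\leq Q^Ce^m$. The sets $E_{R,m}$ overlap at most $C\ell$ times. Lemma \ref{marks} and \eqref{taub} therefore give
\begin{align*}
\E V_R\mu=\E\sum_k\gamma_k^R\mu_k&\leq\sum_m\big(\Lambda^C\E\Phi_m\one_{E_{R,m}}+Q^Ce^{m-\Lambda}|E_{R,m}|\big)\\
&\leq\Lambda^C\E M_R\mu+Q^Ce^{-\Lambda}\omega(R).
\end{align*}
By H\"older's inequality, the definition of $K$ and \eqref{fw},
$$\E M_R\mu\leq(K\mu(R))^{1/q}(\E M_R\omega)^{1/q'}\leq CW\mu(R).$$
Consequently $V_R\leq\Lambda^CW$ on a subset of $R$ carrying at least half of $\mu(R)$.

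Let $\mathcal G(x)$ be the set of $n\in\cS(x)$ for which $V_{R_n}(x)$ obeys this bound. Then $\E[\mu\,\#\mathcal G]\geq\frac12\E\Theta\mu$. In view of \eqref{negl}, it remains to bound $\#\mathcal G(x)$ by $\Lambda^CW$, or by $\Lambda^CW^{1-1/d}$, at a point $x$ outside our negligible sets.

\smallskip
\emph{Step 3. Counting.} Fix such an $x$. For each $i$, list the distinct values among $n_i$ and $\pi(n)_i$, $n\in\mathcal G(x)$, in increasing order. Let $\rho_i(\cdot)\leq2e^\Lambda$ denote the position in this list. For $n\in\mathcal G(x)$ and $i\in D(n)$, there are integers $0\leq l_i\leq C\Lambda$ and $b_i(n)$ such that
\begin{equation}\label{round}
2^{l_i}(b_i(n)-2)<\rho_i(n_i)\leq2^{l_i}b_i(n)\leq\rho_i(\pi(n)_i)<2^{l_i}(b_i(n)+2).
\end{equation}
At the cost of a factor $\Lambda^C$, we restrict to those $n$ having the same set $D=D(n)$ and the same numbers $l_i$. Put $b_i(n)=0$ for $i\notin D$. Let $\mathcal P\subset\Z^d$ be the set of the points $b(n)$, and let $\cL$ be its closure under joins.

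For $b\in\mathcal P$, define $k(b)$ by $\rho_i(k(b)_i)=2^{l_i}b_i$ for $i\in D$ and $k(b)_i=N$ for $i\notin D$. If $b(n)=b$, then $n\leq k(b)\leq\pi(n)$, so (i) gives $u_{k(b)}\leq u_n+(11d+2)\Lambda$. By (iii), each $b$ comes from at most $\Lambda^C$ indices $n$.

Under the hypothesis of \eqref{level}, the values $u_n$ differ from one another by at most $\Lambda$. Then (iii), applied at $k(b)$, bounds even the number of $n$ with $b(n)\leq b$. In that case all chains in $\mathcal P$ have length at most $\Lambda^C$, so $\mathcal P$ is a union of $\Lambda^C$ antichains.

For $b\in\cL$, let $s(b)$ be the corner $\bigvee\{\pi(n):b(n)\leq b\}$, and put
$$\mathcal U(b)=\{k\geq s(b):u_k\leq u_{s(b)}+\Lambda\}.$$
We claim that $\mathcal U(b)\cap\mathcal U(b')=\emptyset$ if $b_i'\geq b_i+4$ for some $i$. Choose $n$ with $b(n)\leq b'$ and $b_i(n)=b_i'$. By \eqref{round}, $n_i>s(b)_i$. So any $k$ in the intersection satisfies
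$$s(b)\leq k[i,n_i]\leq k[i,\pi(n)_i]\leq k.$$
Now (i) and (ii) give $u_k\geq u_{s(b)}+4\Lambda$, a contradiction. Hence each index lies in at most $4^d$ of the sets $\mathcal U(b)$.

If $b\geq b(n)$, then $s(b)\geq n$. By (iv),
$$\#\{b\in\cL:b\geq b(n)\}\leq\Lambda^CV_{R_n}(x)\leq\Lambda^CW.$$
Every element of $\cL$ lies above some $b(n)$, and $\#\cL\leq e^{d\Lambda}$. We may thus apply Lemma \ref{lattice} with the bound $\min\{\Lambda^CW,e^{d\Lambda}\}$. It gives $\#\mathcal P\leq\Lambda^CW$ in general, and $\#\mathcal P\leq\Lambda^CW^{1-1/d}$ under the hypothesis of \eqref{level}.
\end{proof}

\section{Interpolation: proof of the estimates in Theorems \ref{mainthm} and \ref{exponents}}\label{interpolation}

Consider the forms
$$\cB^1(F,G)=\sum_R\sum_{R'}|\langle F,h_R\rangle\langle G,h_{R'}\rangle|,\qquad \cB^2(F,G)=\sum_R\langle F,h_R\rangle^2|G|_R.$$
Here $R'$ runs over $R$ itself and its $2^d$ children, which are obtained by halving every side. The children are needed only for the Hilbert transform. We have $|\langle TF,G\rangle|\leq\cB^1(F,G)$ and $\E(SF)^2|G|=\cB^2(F,G)$.

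Let either $\kappa=1$ and $p\geq2$, or $\kappa=2$ and $p>2$. Put
$$\theta=\kappa/p\in(0,1),\qquad Q=e[w]_{A_p},\qquad \ell=\log Q.$$
We estimate $\cB^\kappa(f\sigma,gw)$. By approximation, we may sum over finitely many rectangles and assume that $f$, $g$ and the Haar functions involved are constant on cubes of side $2^{-N}$. We then replace $w$ and $\sigma$ by their averages over these cubes. This changes neither the forms nor the norms of $f$ and $g$, and it does not increase $[w]_{A_\infty}$ or $[\sigma]_{A_\infty}$. We still have
\begin{equation}\label{ap}
1\leq w_n\sigma_n^{p-1}\leq Q\qquad\text{for all }n,
\end{equation}
so Section \ref{maximal} applies to both weights.

Choose $q\in(1,2)$ with
\begin{equation}\label{qchoice}
2-q>(q+2/p)(1-2/p).
\end{equation}
This is possible because the inequality is strict at $q=1$. For $m\in\Z$, let $\cB_m^\kappa$ be the part of the form coming from rectangles with $e^m\leq w_R<e^{m+1}$. With a large constant $C_0$, put
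\begin{gather*}
t_m=e^m,\qquad s_m=(Q/t_m)^{1/(p-1)},\qquad \mathcal W_m=\{R:|\log w_R-m|\leq C_0\ell\},\\
x_m(A)=\mathcal M_\sigma(A,\mathcal W_m),\qquad y_m(B)=\mathcal M_w(B,\mathcal W_m).
\end{gather*}
On $\mathcal W_m$, the ratios $w_R/t_m$ and $\sigma_R/s_m$ lie in $[Q^{-C},Q^C]$.

The set $\{|\log w-m|\leq C\ell\}$ fills half of each member of $\mathcal W_m$, and these sets overlap at most $C\ell$ times. Hence \eqref{taub} and Proposition \ref{embedding} give
\begin{equation}\label{xm}
\sum_mx_m(A)\lessapprox[\sigma]_{A_\infty}\sigma(A),\qquad \sup_mx_m(A)\lessapprox[\sigma]_{A_\infty}^{1-1/d}\sigma(A).
\end{equation}
The same holds for $y_m$, with $w$ in place of $\sigma$.

\begin{lemma}\label{restricted}
Let $|F|\leq\sigma\one_A$ and $|G|\leq w\one_B$. Put $x=x_m(A)$, $y=y_m(B)$ and $\psi(z)=\min\{z,1/z\}^{c/\ell}$, where $c$ is sufficiently small. Then
\begin{equation}\label{restrictedin}
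\cB_m^\kappa(F,G)\lessapprox Q^\theta x^\theta y^{1-\theta}\,\psi\Big(\frac{xt_m}{ys_m}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $s=s_m$, $t=t_m$, $\bar x=x/s$, $\bar y=y/t$, $\mu=\sigma\one_A$ and $\nu=w\one_B$. Let $\delta,\eta\leq1$ be powers of $2$. Let $\cR$ be the family of rectangles with
$$t\leq w_R<et,\qquad \delta\leq\mu_R/\sigma_R<2\delta,\qquad \eta\leq\nu_R/w_R<2\eta,$$
and let $Z$ be its contribution to the form. Note that $\sigma_R\leq s$ on $\cR$.

Let $E=\bigcup\cR\cap\{|\log w-m|\leq C\ell\}$ and $v=\one_E$. By \eqref{bmo}, we can choose $C$ so that $v_R\geq3/4$ on the members of $\cR$ and on their children. We then choose $C_0$ so that $v_n\geq1/4$ implies $R_n\in\mathcal W_m$. The definitions of $x$ and $y$ give
\begin{equation}\label{sizeE}
|E|\leq Q^C(\delta\eta)^{-2}\min\{\bar x,\bar y\}.
\end{equation}
Let $\Lambda$ be a large multiple of $\log(Q/(\delta\eta))$, and put
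$$e_F=\sum_{R\in\cR}\langle F,h_R\rangle^2,\qquad e_G=\sum_{R\in\cR}\sum_{R'}\langle G,h_{R'}\rangle^2.$$

We use the auxiliary weights
$$\tau^1=\frac{\mu+\delta\sigma}{\delta s},\qquad \tau^2=\frac{\nu+\eta w}{\eta t},\qquad \tau^3=\frac\sigma s+\tau^2.$$
Each satisfies the hypothesis of Proposition \ref{transfer}. Each has average at most $C$ on the members of $\cR$ and on their children.

Since $a+\delta\geq a^{2-q}\delta^{q-1}$ for $a\geq0$, we have
$$\mu_n^2/\tau_n^1\leq\delta^{2-q}s\,\sigma_n(\mu_n/\sigma_n)^q.$$
Apply \eqref{energy} with $D=[d]$ to the pair $(F,\tau^1)$, and likewise to $(G,\tau^2)$. The terms containing $e^{-\Lambda}$ are absorbed by means of \eqref{sizeE}, and we obtain
\begin{equation}\label{two}
e_F\leq\Lambda^C\delta^{2-q}s^2\bar x,\qquad e_G\leq\Lambda^C\eta^{2-q}t^2\bar y.
\end{equation}

The main point is that $e_F$ is also controlled by $\bar y$. Put $\lambda=\sigma_n/s$. By \eqref{ap}, $\tau_n^2\leq2\lambda^{1-p}/\eta$. Since $p\geq2$,
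$$\frac{\lambda^2\tau_n^2}{\lambda+\tau_n^2}\leq\min\{\lambda^2,\,2\lambda^{2-p}/\eta\}\leq2\eta^{-2/p}.$$
Therefore
$$\frac{(|F|_n)^2}{\tau_n^3}\leq\frac{2s^2\eta^{-2/p}}{\tau_n^2}.$$
Apply \eqref{transferin} with $Y=\nu$, $\tau=\tau^3$, $D=[d]$ and $a=1/2$. Then apply \eqref{energy} to the pair $(\nu,\tau^2)$. This yields
\begin{align*}
(\eta t)^2e_F&\leq\Lambda^Cs^2\eta^{-2/p}\sum_{D'\subset[d]}\E\sum_n\one_{\{v_n\geq1/2\}}\beta_n^{[d]\setminus D'}\frac{(\Delta_{D'}\nu_n)^2}{\tau_n^2}\\
&\leq\Lambda^Cs^2\eta^{-2/p}\,\eta^{2-q}t^2\bar y.
\end{align*}
Take a geometric mean with the first bound in \eqref{two}:
$$e_F\leq\Lambda^Cs^2(\delta^{2-q}\bar x)^{2/p}(\eta^{-q-2/p}\bar y)^{1-2/p}.$$

We have $Z\leq C\sqrt{e_Fe_G}$ if $\kappa=1$, and $Z\leq C\eta te_F$ if $\kappa=2$. In both cases, \eqref{qchoice} gives
\begin{equation}\label{fine}
Z\leq\Lambda^C(\delta\eta)^cs^\kappa t\,\bar x^\theta\bar y^{1-\theta}.
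\end{equation}

The function $\Phi$ in \eqref{energy} is supported on a set of measure at most $C|E|$. So the proof of \eqref{two} also gives $e_F\leq\Lambda^CQ^Cs^2|E|$ and $e_G\leq\Lambda^CQ^Ct^2|E|$. By \eqref{sizeE},
\begin{equation}\label{crude}
Z\leq\Lambda^CQ^C(\delta\eta)^{-2}s^\kappa t\min\{\bar x,\bar y\}.
\end{equation}
Take the geometric mean of \eqref{fine} and \eqref{crude}, giving the latter a weight that is a small multiple of $1/\ell$. The result is summable over $\delta$ and $\eta$. Since $s^\kappa t\,\bar x^\theta\bar y^{1-\theta}=Q^\theta x^\theta y^{1-\theta}$, the lemma follows.
\end{proof}

We take $c$ so small that the right side of \eqref{restrictedin} is nondecreasing in $x$ and in $y$.

We shall use an elementary summation. For numbers $x_j\geq0$, put
$$\Psi(z)=\sum_{j\in\Z}2^jx_j^{1/p}\psi(x_j/z)^{1/\kappa}.$$
Group the indices $j$ according to the dyadic interval containing $x_j$. Within a group, the sum of $2^jx_j^{1/p}$ is comparable to its largest term. Since $\sum_i\psi(2^i)^{1/\kappa}\leq C\ell$, Young's convolution inequality gives
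\begin{equation}\label{young}
\sum_{i\in\Z}\ \sup_{2^i\leq z<2^{i+1}}\Psi(z)^p\lessapprox\sum_j2^{pj}x_j.
\end{equation}

\begin{proof}[Proof of \eqref{strong}--\eqref{strongexp}]
Let $A_j=\{2^{j-1}<|f|\leq2^j\}$ and $B_k=\{2^{k-1}<|g|\leq2^k\}$.

\emph{Strong type.} Fix $m$, define $\Psi$ using $x_j=x_m(A_j)$, and put $z_k=y_m(B_k)s_m/t_m$. The triangle inequality and Lemma \ref{restricted} give
$$\cB_m^\kappa(f\sigma,gw)\lessapprox Q^\theta\sum_k2^ky_m(B_k)^{1-\theta}\Psi(z_k)^\kappa.$$
Group the indices $k$ according to the dyadic interval containing $z_k$. By H\"older's inequality and \eqref{young},
$$\cB_m^\kappa(f\sigma,gw)\lessapprox Q^\theta\Big(\sum_j2^{pj}x_m(A_j)\Big)^\theta\Big(\sum_k2^{k/(1-\theta)}y_m(B_k)\Big)^{1-\theta}.$$
Sum over $m$, using H\"older's inequality and \eqref{xm}. We obtain
\begin{equation}\label{formstrong}
\cB^\kappa(f\sigma,gw)\lessapprox Q^\theta[\sigma]_{A_\infty}^\theta[w]_{A_\infty}^{1-\theta}\|f\|_{L^p(\sigma)}^\kappa\|g\|_{L^{1/(1-\theta)}(w)}.
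\end{equation}

\emph{Weak type.} Suppose that $|g|\leq\one_B$. In \eqref{restrictedin} we may replace $x_m(A_j)$ and $y_m(B)$ by the larger numbers
$$x_j=C\ell^C[\sigma]_{A_\infty}^{1-1/d}\sigma(A_j),\qquad \tilde y_m=\sum_{m'}e^{-|m-m'|/2}y_{m'}(B).$$
Now $\Psi$ does not depend on $m$. The numbers $z_m=\tilde y_ms_m/t_m$ satisfy $z_{m+1}\leq e^{1/2-p'}z_m$, so each dyadic interval contains at most two of them. By H\"older's inequality, \eqref{young} and \eqref{xm},
\begin{equation}\label{formweak}
\begin{split}
\cB^\kappa(f\sigma,gw)&\lessapprox Q^\theta\sum_m\tilde y_m^{1-\theta}\Psi(z_m)^\kappa\\
&\lessapprox Q^\theta[\sigma]_{A_\infty}^{\theta(1-1/d)}[w]_{A_\infty}^{1-\theta}\|f\|_{L^p(\sigma)}^\kappa w(B)^{1-\theta}.
\end{split}
\end{equation}
When $\kappa=1$, the two functions play symmetric roles in this summation. So for $|f|\leq\one_A$ and arbitrary $g$,
\begin{equation}\label{formdual}
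\cB^1(f\sigma,gw)\lessapprox Q^{1/p}[\sigma]_{A_\infty}^{1/p}[w]_{A_\infty}^{(1-1/d)/p'}\sigma(A)^{1/p}\|g\|_{L^{p'}(w)}.
\end{equation}

\emph{Conclusion.} We have $\|f\sigma\|_{L^p(w)}=\|f\|_{L^p(\sigma)}$. Hence \eqref{formstrong} and \eqref{formweak} prove \eqref{strong} and \eqref{weak} for $p\geq2$, and their versions for $S$ when $p>2$.

For $p<2$, apply \eqref{formstrong} and \eqref{formdual} with the exponent $p'$ and the weight $\sigma$. Then use $T^*=T$ and $[\sigma]_{A_{p'}}^{1/p'}=[w]_{A_p}^{1/p}$. Finally, bounding both $A_\infty$ characteristics in terms of $[w]_{A_p}$ gives \eqref{weakexp} and \eqref{strongexp}.
\end{proof}

\section{Sharpness}\label{sharpness}

\subsection{The mixed strong-type bound}\label{power}
We recall the classical examples with power weights in one variable (cf. \cite{Bu,CMP}). Let $a,b\geq2$.

For $w_1(x)=|x|^{1/a-1}$, the characteristics $[w_1]_{A_p}$, $[w_1]_{A_\infty}$, $[\sigma_1]_{A_\infty}$ are comparable to $a$, $a$, $1$. A suitable martingale transform has norm at least $ca$, and $S$ has norm at least $ca^{1/2}$.

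For $w_2(x)=|x|^{(p-1)(1-1/b)}$, the three characteristics are comparable to $b^{p-1}$, $1$, $b$, and both norms are at least $cb$.

If $d\geq2$, take $w=w_1(x_1)w_2(x_2)$ and use tensor products. The norms are then at least $cab$ for $T$ and $ca^{1/2}b$ for $S$. Apart from $K_w$, these are the values of the strong-type bounds in Theorem \ref{mainthm}.

\subsection{The weak-type bound}
For arbitrarily large integers $K$, we construct $w$, $F$ and $T$ such that $[w]_{A_p}\leq CK$ and
\begin{equation}\label{lower}
\min\Big\{\frac{\|TF\|_{L^{p,\infty}(w)}}{K},\frac{\|SF\|_{L^{p,\infty}(w)}}{K^{1/2}}\Big\}\geq cK^{\frac{d-1}{d\,p(p-1)}}\|F\|_{L^p(w)}.
\end{equation}
This shows that the exponents in \eqref{weak} and \eqref{weakexp} are optimal. Letting $d\to\infty$ then gives the assertion about \eqref{strongexp}.

\smallskip
\emph{The building block.} As in \cite{BCOR}, we test point masses against rectangles of a fixed volume. Let $t$ be a large integer, and call the dyadic cubes of side $2^{-t-1}$ \emph{cells}. Let $\mathcal H$ be the family of dyadic rectangles of volume $2^{-t}$. Each point lies in $m=\binom{t+d-1}{d-1}$ of them.

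Choose $k=\lfloor2^t/(4m)\rfloor$ cells $z_1,\dots,z_k$ independently and uniformly at random, and put
$$\phi=2^{-t}\sum_j\frac{\one_{z_j}}{|z_j|},\qquad\text{so that}\qquad \E\phi\leq\frac1{4m},\quad \phi\leq2^{d(t+1)}.$$

Fix a point $y$. The members of $\mathcal H$ containing $y$ cover a set of measure at most $m2^{-t}$. In each of them, consider the child that lies opposite to $y$ in all directions. It meets no other member of $\mathcal H$ containing $y$, and these children have total measure $m2^{-t-d}$.

So, with probability at least $c$, exactly one $z_j$ lies in the union of the rectangles, and it lies in one of these children. In that case
\begin{equation}\label{block}
\phi(y)=0,\qquad (-1)^d\langle\phi,h_R\rangle h_R(y)=
\begin{cases}1&\text{for one }R\in\mathcal H,\\0&\text{for all other }R\in\mathcal H.\end{cases}
\end{equation}
Fix a choice of cells for which \eqref{block} holds on a set of measure at least $c$.

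Next we use Rubio de Francia's algorithm. Put
$$L=2(t+1)^d,\qquad \phi^\#=\sum_{j\geq0}L^{-j}M^j\phi,\qquad s=1+\phi^\#.$$
Then $s\geq1+\phi$ and $Ms\leq Ls$. Also,
$$\|\phi^\#\|_{1+1/t}\leq2\|\phi\|_{1+1/t}\leq Ct^{1-d}.$$
The weak $(1,1)$ inequality in one variable and Doob's inequality in the others give $|\{M\phi^\#>\lambda\}|\leq C/\lambda$. Hence there is a union of cells $E$, of measure $\rho\in[c,1/2]$, on which \eqref{block} holds and $Ms\leq C$.

\smallskip
\emph{Encoding independent copies.} Let $K=\lceil t^{d(p-1)}\rceil$. We define independent, uniformly distributed cells $y^0,\dots,y^{K-1}$ as functions of $x\in[0,1)^d$.

Divide the first binary digits of each $x_i$ into $K$ consecutive blocks. Each block consists of $d(t+1)$ \emph{key} digits followed by $t+1$ \emph{data} digits. Add the $d$ keys of block $j$ digitwise modulo $2$, and cut the sum into $d$ consecutive strings of length $t+1$. The digits of the $i$-th coordinate of $y^j$ are obtained by adding the $i$-th string, modulo $2$, to the data digits of block $j$ of $x_i$.

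Condition on $x$ lying in a dyadic rectangle. Let $j$ be the first block that is not fully determined, if there is one. Then $y^0,\dots,y^{j-1}$ are fixed. In each coordinate of $y^j$ an initial string of digits is fixed, and the remaining digits are independent and uniform. So $y^j$ is uniform on a dyadic rectangle. The later cells are independent and uniform, because each involves a key that is entirely unknown.

\smallskip
\emph{The weight.} Let $J$ be the first $j$ with $y^j\notin E$, and let $J=K$ if there is none. Define
$$w=\begin{cases}\rho^{-J}s(y^J)^{1-p}&\text{if }J<K,\\K\rho^{-K}&\text{if }J=K,\end{cases}\qquad
F=\begin{cases}\phi(y^J)&\text{if }J<K,\\0&\text{if }J=K.\end{cases}$$
Summing over the values of $J$, we get
$$\E[w\mid J>j]\leq2K\rho^{-j-1},\qquad \E[\sigma\mid J>j]\leq C\rho^{j/(p-1)}.$$

Consider a dyadic rectangle on which $w$ is not constant. On it, for some $j$, we have $J\geq j$, the cell $y^j$ is uniform on a dyadic rectangle $R$, and the later cells are uniform. If $R\cap E=\emptyset$, the $A_p$ product is at most $(s_R/\inf_Rs)^{p-1}\leq L^{p-1}$. If $R\cap E\neq\emptyset$, then $s_R\leq C$. The averages of $w$ and $\sigma$ are then at most $CK\rho^{-j}$ and $C\rho^{j/(p-1)}$. In all cases we get $[w]_{A_p}\leq CK$. Furthermore,
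$$w(\{J=K\})=K,\qquad \E F^pw\leq K\,\E\phi^ps^{1-p}\leq K\,\E\phi\leq CKt^{1-d}.$$

\smallskip
\emph{The transform.} Say that a dyadic rectangle is of \emph{stage} $j$ if it fixes exactly the blocks before $j$, all keys of block $j$, and a total of $t$ data digits of block $j$. It confines $y^j$ to some $R\in\mathcal H$, and on it the Haar function is a multiple of $h_R(y^j)$. Let $T$ have coefficient $(-1)^d$ on the rectangles of all stages, and $0$ on all others.

On $\{J\geq j\}$, the conditional expectation of $F$ given blocks $0,\dots,j$ equals $(\phi+c_j\one_E)(y^j)$, where $0\leq c_j\leq2\E\phi\leq1/(2m)$. Each of the $m$ Haar terms of $c_j\one_E$ at a given point is at most $c_j$ in absolute value. By \eqref{block}, on $\{J=K\}$ every stage contributes at least $1/2$ to $TF$ and at least $1/4$ to $(SF)^2$.

Thus $TF\geq K/2$ and $SF\geq\sqrt K/2$ on a set of $w$-measure $K$. Since $t^{(d-1)/p}\geq cK^{(d-1)/(dp(p-1))}$, this proves \eqref{lower}. The proofs of Theorems \ref{mainthm} and \ref{exponents} are complete.

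\section{Proof of Theorem \ref{hilbert}}

We use Petermichl's representation \cite{Pe1}, in the form given in \cite{Hy}. It states that, on $L^2(\R)$, the Hilbert transform is a constant multiple of the average of the shifts
$$h_I\mapsto2^{-1/2}(h_{I_-}-h_{I_+})$$
over a probability space of translated and dilated dyadic lattices. Choosing the lattices independently in the $d$ variables, we obtain
$$|\langle H_1\cdots H_dF,G\rangle|\leq C\sup\cB^1(F,G),\qquad F,G\in L^2(\R^d).$$
The supremum is over the forms $\cB^1$ associated with products of such lattices.

Any finite family of rectangles of a product lattice is contained in at most $2^d$ disjoint rectangles of that lattice. A translation and a dilation in each variable map each of these onto $[0,1)^d$, and the dyadic characteristics of the resulting weights are bounded by the original rectangular ones. Hence \eqref{formstrong}, \eqref{formweak} and \eqref{formdual} hold uniformly over the lattices.

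The adjoint of $H_1\cdots H_d$ is $(-1)^dH_1\cdots H_d$. The upper bounds for all $1<p<\infty$ therefore follow by density and duality, as at the end of Section \ref{interpolation}.

Finally, the one-dimensional Hilbert transform has norm at least $ca$ on $L^p(w_1)$ and at least $cb$ on $L^p(w_2)$, for the power weights of Section \ref{power}; see \cite{Bu}. Their tensor product shows that \eqref{strong} is sharp for $d\geq2$. \qed

\end{document}
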